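# Hilbert coefficients and regularity bounds independent of the dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove versions of the regularity theorems of Mumford and Gotzmann in which the dimension does not appear. Over an Artinian local ring of given length, the regularity, the depth defect and the Hilbert numerator of an unmixed standard algebra are controlled by its codimension and its first two Hilbert coefficients. Semistable reflexive sheaves with given rank, $c_1$ and $c_2$ have finitely many Betti tables on all projective spaces together. A semistable vector bundle on $\mathbb P^n$ in characteristic zero has regularity at most $3\Delta-\mu$, and it splits if $n\ge 6\Delta$.

## Introduction

Let $(R_0,\mathfrak m,k)$ be an Artinian local ring, $R=R_0[X_1,\dots,X_b]$, and $S=R/I$ a standard algebra of dimension $d$. The basic link between its Hilbert coefficients $e_i(S)$ and its cohomology is the following.

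**[Mumford 1966, Gotzmann 1978]** If $R_0$ is a field, the Hilbert polynomial of $S$ bounds the regularity of the ideal sheaf of $I$.

See [Mum66], [Got78]. Blancafort [Bla95] extended this to equicharacteristic $R_0$ and wrote the bound as a polynomial in $e_0,\dots,e_{d-1}$, of degree $2^{d-1}$ in $e_0$. Dung and Hoa [DH16] showed that fewer coefficients suffice when the depth is large. Under purity assumptions, still fewer are needed.

**[Grothendieck 1961, Maruyama 1981, Langer 2004]** Fix a projective space. The pure quotients of a given sheaf with given $e_0,e_1$ form a bounded family. So do the reflexive sheaves with given rank, $c_1$, $c_2$ and maximal slope.

See [Gro61], [Mar81], [Lan04]. All these bounds depend on the dimension. A bound of a different nature was conjectured by Stillman.

**[Ananyan–Hochster 2020]** The size and the degrees of a presentation of a graded module over a polynomial ring bound its whole free resolution, whatever the number of variables.

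See [AH20]. For nondegenerate prime ideals over an algebraically closed field the multiplicity is enough [CCMPV19]. Other uniform bounds start from syzygies [CD24] or from entries of the cohomology table [ESS19]. For unmixed ideals, however, height and multiplicity do not bound the projective dimension [HMMS16]. We therefore consider three problems.

**(Q1)** Which Hilbert coefficients control a standard algebra, independently of $b$?

**(Q2)** Is the theorem of Maruyama and Langer uniform in the dimension?

**(Q3)** When can the bounds be made explicit and small?

**Theorem A.** *For every $C$ there is $N$ with the following property. Suppose that $R_0$ has length at most $C$, that $I$ has height $h$, that all associated primes of $I$ have height at most $c\le C$, and that $|e_i(S)|\le C$ for $i\le c-h+1$. Then $I$ is generated by at most $N$ forms,*
$$\operatorname{reg}S\le N,\qquad \operatorname{depth}S\ge b-N,$$
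*and the numerator of the Hilbert series of $S$ lies in a finite set depending only on $C$.*

For an unmixed ideal only $e_0$ and $e_1$ are involved. The ring $R_0$ need not contain a field.

**Theorem B.** *For every $C$ there is $N$ with the following property. Let $\mathcal F$ be a reflexive sheaf on $\mathbb P^n$, $n\ge2$, over any field. Suppose that its rank, $|c_1|$, $c_2$ and $\mu_{\max}$ are at most $C$. Then the minimal free resolution of $\Gamma_*(\mathcal F)$ has total rank at most $N$ and twists in $[-N,N]$.*

**Theorem C.** *Let $\mathcal F$ be a slope semistable reflexive sheaf on $\mathbb P^n$, $n\ge2$, of rank $r$, slope $\mu$ and discriminant $\Delta=2rc_2-(r-1)c_1^2$.*

*(i) For every integer $m\ge 2\Delta/r-\mu$, the sheaf $\mathcal F(m)$ is generated by global sections at every point where $\mathcal F$ is locally free.*

*(ii) If $\mathcal F$ is locally free and the characteristic is zero, then $\operatorname{reg}\mathcal F\le3\Delta-\mu$. Moreover $\Delta>n/6$, unless $\mathcal F\cong\mathcal O(a)^r$.*

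Thus for semistable bundles Mumford's bound can be taken linear and independent of $n$, and Bogomolov's inequality improves linearly with $n$. All three estimates are optimal up to a constant factor. The last one is a quantitative form, in every rank, of the Babylonian tower theorem [BV74], [Tyu76], [Sat78].

The function $N$ comes from [AH20], and we do not compute it. This input cannot be avoided, since Theorem B contains Stillman's conjecture. Theorem C does not use it.

Several ingredients have known origins. The Noether normalization argument of Section 2 is the one behind Grothendieck's lemma. The invariant $\delta$ of Section 3 is due to Elencwajg and Forster [EF80], whose cohomology bounds depend on $n$. Proposition 3.2 adapts Langer's restriction argument [Lan04]. Passing from global generation to regularity by a vanishing theorem follows the model of [BEL91].

Section 1 fixes notations. Theorems A, C and B are proved in Sections 2, 3 and 4 respectively. In Section 5 we characterize the Hilbert polynomials of Cohen–Macaulay subschemes of large dimension and discuss sharpness.

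## 1 Notations

Put $P=R/\mathfrak mR=k[X_1,\dots,X_b]$. Modules are finitely generated and graded, $\lambda$ denotes length, and $\operatorname{codim}M=b-\dim M$. We write
$$\sum_j\lambda(M_j)t^j=\frac{K_M(t)}{(1-t)^b},\qquad K_M(t)=\sum_{i\ge0}\kappa_i(M)(1-t)^i .$$
The integers $\kappa_i$ are additive on exact sequences. If $\operatorname{codim}M=h$, then $\kappa_i(M)=0$ for $i<h$, $\kappa_h(M)>0$, and $\kappa_{h+i}(M)=(-1)^ie_i(M)$. Regularity is defined through the modules $H^i_{R_+}(M)$.

Replacing $R_0$ by $R_0[Y]_{\mathfrak m[Y]}$ changes neither the hypotheses nor the conclusions of Theorem A. So we assume that $k$ is infinite.

**Definition 1.1** A module is *$C$-generated* if it is generated by at most $C$ homogeneous elements with degrees in $[-C,C]$. A $P$-module is *$C$-resolved* if its minimal free resolution has total rank at most $C$ and twists in $[-C,C]$. An $R$-module is *$C$-bounded* if it has a filtration of length at most $C$ whose quotients are $C$-resolved $P$-modules.

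From now on $C'$ denotes a number depending only on the constant $C$ of the statement at hand. It may change from line to line.

**Theorem 1.2** ([AH20], Theorem D(a)) *Let $U$ be a graded module over a polynomial ring over a field. If $U$ has a presentation with at most $C$ generators and $C$ relations, all with degrees in $[-C,C]$, then $U$ is $C'$-resolved.*

**Lemma 1.3** *Assume that $\lambda(R_0)\le C$ and that $U$ is $C$-bounded.*

*(i) We have $\operatorname{reg}U\le C'$ and $\operatorname{depth}U\ge b-C'$, and $K_U$ lies in a finite set depending only on $C$. If $R_0=k$, then $U$ is $C'$-resolved.*

*(ii) The kernel of a surjection from a $C$-generated module onto $U$ is $C'$-generated.*

**Proof.** Part (i) follows from the long exact sequences of local cohomology, additivity, and the horseshoe lemma.

For (ii), induction on the filtration reduces us to a $C$-resolved $P$-module $U$. We may also assume that the source is a free $R$-module $F$. The kernel is generated by $\mathfrak mF$ and by lifts of generators of $\ker(F/\mathfrak mF\to U)$. This last module is the direct sum of the first syzygy of $U$ and a free summand of $F/\mathfrak mF$. □

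For sheaves we work over an algebraically closed field, since the statements are insensitive to field extension. Chern classes on $\mathbb P^n$ are regarded as integers. For a reflexive sheaf $\mathcal F$ of rank $r$ we put
$$\mu=c_1/r,\qquad \mathrm{ch}_2=\tfrac12c_1^2-c_2,\qquad D=\Delta/r=r\mu^2-2\,\mathrm{ch}_2 .$$
The largest slope of a nonzero subsheaf is $\mu_{\max}$.

Let $\ell$ be a line along which $\mathcal F$ is locally free, and write $\mathcal F|_\ell=\bigoplus_{j=1}^r\mathcal O(a_j)$. We define
$$v(\ell)=\sum_j(a_j-\mu)^2,\qquad \delta(\ell)=c_2-\sum_{i<j}a_ia_j=\tfrac12\sum_ja_j^2-\mathrm{ch}_2=\frac{v(\ell)+D}{2}.$$
The integer $\delta(\ell)$ is unchanged by twisting or dualizing $\mathcal F$.

## 2 A regularity theorem for standard algebras

We begin with modules over $P$.

**Lemma 2.1** *Let $M$ be a $C$-generated $P$-module with $\operatorname{codim}M\ge h$, where $h\le C$ and $\kappa_h(M)\le C$. Let $U$ be the quotient of $M$ by its largest submodule of codimension greater than $h$. Then:*

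*(i) $\kappa_{h+1}(M)\ge\kappa_{h+1}(U)\ge-C'$.*

*(ii) If $\kappa_{h+1}(U)\le C$, then $U$ is $C'$-resolved.*

**Proof.** The first inequality holds because $\kappa_{h+1}\ge0$ on modules of codimension greater than $h$. For the rest we may assume $U\ne0$.

All associated primes of $U$ have height $h$. After a linear change of variables, $U$ is therefore finite and torsion-free over $P'=k[X_{h+1},\dots,X_b]$, of rank $e=\kappa_h(M)$.

For $i\le h$, consider multiplication by $X_i$ on $U\otimes\operatorname{Frac}P'$. Its eigenvalues are integral over the normal ring $P'$, so its characteristic polynomial has coefficients in $P'$. This polynomial has degree $e$ and annihilates $U$. Hence $U$ is generated over $P'$ by the products of the given generators with the monomials in $X_1,\dots,X_h$ whose exponents are less than $e$. In particular $U$ is $C'$-generated over $P'$.

Choose $e$ of these generators that are linearly independent, of degrees $d_1,\dots,d_e$. They span a free $P'$-module $F\subseteq U$. The $P'$-module $U/F$ is torsion, so
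$$0\le\gamma:=\kappa_{h+1}(U/F)=\kappa_{h+1}(U)+d_1+\dots+d_e .$$
This proves (i).

Under the hypothesis of (ii) we have $\gamma\le C'$. Let $g$ be the product of the forms $p^{\lambda((U/F)_{(p)})}$, taken over the height one primes $(p)$ of $P'$. It has degree $\gamma$. The inclusion $gU\subseteq F$ holds at every height one prime, and hence holds globally because $F$ is free.

So $U(-\gamma)\cong gU$ is a $C'$-generated submodule of $F$. Theorem 1.2, applied to $F/gU$, shows that $U$ is $C'$-resolved over $P'$.

To present $U$ over $P$, take a presentation over $P'$ and add the relations expressing $X_iu$ in terms of the generators, for $i\le h$ and each generator $u$. A second application of Theorem 1.2 gives (ii). □

**Lemma 2.2** *Assume $\lambda(R_0)\le C$. Let $M$ be a $C$-generated $R$-module with $\operatorname{codim}M\ge h$, where $h\le C$ and $\kappa_h(M)\le C$. Then $\kappa_{h+1}(M)\ge-C'$.*

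**Proof.** Apply Lemma 2.1(i) to the modules $\mathfrak m^iM/\mathfrak m^{i+1}M$. At most $C$ of them are nonzero, each is $C'$-generated, and each has $\kappa_h\le C$. □

The main result of this section needs no assumption on associated primes.

**Theorem 2.3** *Assume $\lambda(R_0)\le C$ and $c\le C$. Let $M$ be a $C$-generated $R$-module with $\kappa_i(M)\le C$ for $0\le i\le c+1$. Then the quotient of $M$ by its largest submodule of codimension greater than $c$ is $C'$-bounded.*

**Proof.** Passing to this quotient preserves $\kappa_0,\dots,\kappa_c$ and does not increase $\kappa_{c+1}$. So we may assume that $M\ne0$ and that every nonzero submodule of $M$ has codimension at most $c$.

Put $h=\operatorname{codim}M$. Let $U$ be the quotient of $M/\mathfrak mM$ by its largest submodule of codimension greater than $h$, and let $M_1=\ker(M\to U)$. Since $\mathfrak m$ is nilpotent, $M/\mathfrak mM$ has codimension $h$. Thus $0<\kappa_h(U)\le C$.

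The module $M_1/\mathfrak mM$ has codimension greater than $h$. By Lemma 2.2,
$$\kappa_{h+1}(M_1)\ge\kappa_{h+1}(\mathfrak mM)\ge-C' .$$
As $h+1\le c+1$, we obtain
$$\kappa_{h+1}(U)=\kappa_{h+1}(M)-\kappa_{h+1}(M_1)\le C'.$$
By Lemma 2.1(ii), $U$ is $C'$-resolved.

Lemma 1.3 now shows that $M_1$ is $C'$-generated and that $\kappa_i(M_1)\le C'$ for $i\le c+1$. So $M_1$ satisfies our hypotheses with a new constant, and $\kappa_h(M_1)<\kappa_h(M)$.

After at most $C$ repetitions we reach a submodule of codimension greater than $h$, with a constant that still depends only on $C$. After at most $c+1$ such rounds we reach a submodule of codimension greater than $c$, which is zero. The submodules constructed along the way form the required filtration. □

**Proof of Theorem A.** We have $|\kappa_i(S)|\le C$ for $i\le c+1$, and $S$ has no nonzero submodule of codimension greater than $c$. By Theorem 2.3, $S$ is $C'$-bounded. Now apply Lemma 1.3, using the surjection $R\to S$ for part (ii). □

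## 3 Linear bounds for reflexive sheaves

Let $\mathcal F$ be reflexive on $\mathbb P^n$, $n\ge2$, and let $p$ be a point where it is locally free. Let $\sigma:X\to\mathbb P^n$ be the blow-up of $p$, with exceptional divisor $\Theta$. Let $\pi:X\to\mathbb P^{n-1}$ be the projection, whose fibres are the lines through $p$. If $H=\sigma^*\mathcal O(1)$, then $\pi^*\mathcal O(1)=H-\Theta$.

For a general line $\Lambda\subseteq\mathbb P^{n-1}$, the surface $Y=\pi^{-1}(\Lambda)$ is the blow-up at $p$ of a plane $\Pi$. The sheaf $\mathcal F$ is locally free along $\Pi$, because its singular locus has codimension at least three.

We cut out $\Lambda$ by successive general hyperplanes, which avoid any prescribed finite set of associated points. We may therefore assume the following for finitely many given torsion-free sheaves on $X$:

- Their restrictions to $Y$ are torsion-free, and given exact sequences between them remain exact. (Embed each sheaf in a locally free one, and cut by a sequence that is regular on the quotient.)
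- Their direct images under $\pi$ commute with restriction to $\Lambda$. (At each step, cut by an element that is regular on $R^1\pi_*$.)

The first result produces sections from the splitting type on a single line.

**Proposition 3.1** *Let $\ell$ be a line along which $\mathcal F$ is locally free, with splitting type $(a_j)$. Then $\delta(\ell)\ge0$. For all $m\ge\delta(\ell)-\min_ja_j$, the sheaf $\mathcal F(m)$ is generated by global sections at every point of $\ell$.*

**Proof.** After twisting we may assume $\min a_j=0$. Put $B=\max a_j$. Choose any $p\in\ell$, and let $y\in\mathbb P^{n-1}$ be the point corresponding to $\ell$.

The sheaf $E=\pi_*\sigma^*\mathcal F$ is torsion-free. Since $H^1(\mathcal F|_\ell)=0$, near $y$ it is locally free of rank $\rho=c_1+r$, with fibre $H^0(\mathcal F|_\ell)$ at $y$. Also $R^1\pi_*\sigma^*\mathcal F$ vanishes near $y$, and $\pi^*E\to\sigma^*\mathcal F$ is surjective along $\ell$.

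*The degree of $E$.* On the general line $\Lambda$, the first higher direct image of $\sigma^*\mathcal F|_Y$ is torsion. Hence
$$\rho+\deg E=\chi(E|_\Lambda)\ge\chi(\sigma^*\mathcal F|_Y)=\chi(\mathcal F|_\Pi)=r+\tfrac32c_1+\mathrm{ch}_2 .$$
That is, $\deg E\ge\frac12c_1+\mathrm{ch}_2$.

*An embedding of $E$.* Trivialize $\mathcal F$ near $p$, and choose an affine chart with origin $p$. The blow-up of this chart is the total space of $\mathcal O_{\mathbb P^{n-1}}(-1)$. Restriction to the divisor $(B+1)\Theta$ therefore gives a map
$$E\longrightarrow\bigoplus_{i=0}^{B}\mathcal O(i)^r .$$
At $y$, it sends a section of $\mathcal F|_\ell$ to its Taylor expansion at $p$ up to order $B$.

Filter $H^0(\mathcal F|_\ell)$ by order of vanishing at $p$. The $i$-th graded piece has dimension $n_i=\#\{j:a_j\ge i\}$ and embeds in the fibre of $\mathcal O(i)^r$. Choose $n_i$ of these $r$ summands onto which it projects isomorphically.

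We obtain a map $E\to L=\bigoplus_i\mathcal O(i)^{n_i}$. At $y$ it is block triangular with invertible diagonal blocks. So it is an isomorphism near $y$, and it is injective. Its determinant is a form $g$ with $g(y)\ne0$, of degree
$$m_0=\deg L-\deg E\le\sum_j\binom{a_j+1}{2}-\tfrac12c_1-\mathrm{ch}_2=\delta(\ell).$$
In particular $\delta(\ell)\ge0$.

*Sections.* The form $g$ annihilates $L/E$ outside a closed set $Z$ of codimension at least two, with $y\notin Z$. Multiplication by $g$ thus defines a map $L(-m_0)\to E$ outside $Z$, which is an isomorphism near $y$. As $L$ is globally generated, we get a map $\mathcal O(-m_0)^s\to E$ outside $Z$, for some $s$, which is surjective near $y$.

Pull this map back by $\pi$ and compose with $\pi^*E\to\sigma^*\mathcal F$. The result gives $s$ sections of $\mathcal F(m_0)$, defined outside $p$ and the cone over $Z$. They generate $\mathcal F(m_0)$ along $\ell\setminus\{p\}$. Since $\mathcal F$ is reflexive, they extend to $\mathbb P^n$.

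Multiplication by linear forms gives the same conclusion for every $m\ge m_0$. Finally, $p\in\ell$ was arbitrary. □

Next we bound the splitting type through every point where $\mathcal F$ is locally free.

**Proposition 3.2** *Put $\alpha=\mu_{\max}-\mu$. Let $p$ be any point where $\mathcal F$ is locally free, and let $\ell$ be a general line through $p$. Then*
$$v(\ell)\le D+2\alpha r\sqrt{v(\ell)}.$$
*In particular $v(\ell)\le D$ if $\mathcal F$ is semistable.*

**Proof.** We first claim that $\mathrm{ch}_2(\mathcal E)\le0$ for every torsion-free sheaf $\mathcal E$ on $Y$ that is trivial on the generic fibre of $Y\to\Lambda$.

Let $s$ be its rank, and write $c_1(\mathcal E)=\beta f$, where $f$ is the class of a fibre. The map $\pi^*\pi_*\mathcal E\to\mathcal E$ is generically an isomorphism, so $\deg\pi_*\mathcal E\le\beta$. The sheaf $R^1\pi_*\mathcal E$ is torsion, so $\chi(\mathcal E)\le s+\beta$. On the other hand, Riemann–Roch gives $\chi(\mathcal E)=s+\beta+\mathrm{ch}_2(\mathcal E)$. This proves the claim.

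On the generic fibre of $\pi$, write $\sigma^*\mathcal F$ as $\bigoplus_{i=1}^{u}\mathcal O(b_i)^{r_i}$ with $b_1>\dots>b_u$. This is also the splitting type on $\ell$. Let $\mathcal G_i\subseteq\sigma^*\mathcal F$ be the saturated subsheaf extending the sum of the first $i$ terms. Put
$$\mathcal Q_i=\mathcal G_i/\mathcal G_{i-1},\qquad d_i=c_1(\mathcal Q_i)\cdot H^{n-1}.$$
Since $H\cdot\Theta=0$, we also have $d_i=c_1(\mathcal Q_i|_Y)\cdot H$.

The claim applies to $\mathcal Q_i(-b_iH)|_Y$ and gives
$$\mathrm{ch}_2(\mathcal Q_i|_Y)-b_id_i+\tfrac12r_ib_i^2\le0 .$$
Summing over $i$, we get $\sum r_ib_i^2\le2\sum b_id_i-2\,\mathrm{ch}_2(\mathcal F)$. Since $\sum d_i=\sum r_ib_i=r\mu$, this can be rewritten as
$$v(\ell)\le D+2\sum_i(b_i-\mu)(d_i-r_i\mu).$$

The subsheaf $\sigma_*\mathcal G_i\subseteq\mathcal F$ has rank $\rho_i=r_1+\dots+r_i$ and degree $d_1+\dots+d_i$. Hence $\sum_{j\le i}(d_j-r_j\mu)\le\alpha\rho_i$, and this sum is zero for $i=u$. Summation by parts gives
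$$\sum_i(b_i-\mu)(d_i-r_i\mu)\le\alpha\sum_{i<u}(b_i-b_{i+1})\rho_i=\alpha r(\mu-b_u)\le\alpha r\sqrt{v(\ell)}.\qquad\square$$

**Proof of Theorem C.** (i) Let $p$ be a point where $\mathcal F$ is locally free, and let $\ell$ be a general line through it. By Proposition 3.2,
$$0\le v(\ell)\le D,\qquad \delta(\ell)\le D,\qquad -\min a_j\le\sqrt D-\mu .$$

Suppose that $\delta(\ell)=0$. Then $v(\ell)=D=0$, so all $a_j$ equal $\mu$. By Proposition 3.1 there is an injection $\mathcal O^r\to\mathcal F(-\mu)$. Its determinant has degree zero, so it is an isomorphism in codimension one. By reflexivity $\mathcal F\cong\mathcal O(\mu)^r$, and all the assertions are clear.

Otherwise $r\ge2$ and $D\ge\delta(\ell)\ge1$. Then $\delta(\ell)-\min a_j\le2D-\mu$, and Proposition 3.1 proves (i).

(ii) We may assume $r\ge2$ and $\mathcal F\not\cong\mathcal O(\mu)^r$. Put $m=\lfloor2D-\mu\rfloor$ and $m'=\lfloor2D+\mu\rfloor$. The integer $\delta(\ell)-\min a_j$ above is at most $m$, so $\mathcal F(m)$ is globally generated. The same holds for $\mathcal F^*(m')$.

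We use the vanishing theorem of Griffiths ([Laz04], §7.3.A). It states that, in characteristic zero, $H^i(\omega\otimes\mathcal E\otimes\det\mathcal E\otimes\mathcal L)=0$ for $i>0$ when $\mathcal E$ is a nef bundle and $\mathcal L$ is an ample line bundle. Taking $\mathcal E=\mathcal F(m)$, we obtain
$$H^i(\mathcal F(j))=0\quad\text{for } i>0,\quad j\ge m+r(m+\mu)-n. \tag{1}$$
Therefore
$$\operatorname{reg}\mathcal F\le m+r(m+\mu)\le2(r+1)D-\mu\le3\Delta-\mu .$$

The same argument for $\mathcal F^*$, together with Serre duality, gives
$$H^i(\mathcal F(j))=0\quad\text{for } i<n,\quad j\le-1-m'-r(m'-\mu). \tag{2}$$
If $n\ge(r+1)(m+m')$, the ranges in (1) and (2) cover all integers $j$. By Horrocks' criterion $\mathcal F$ is then a direct sum of line bundles. These all have degree $\mu$ by semistability, contrary to our assumption. Hence
$$n<(r+1)(m+m')\le4(r+1)D\le6\Delta.\qquad\square$$

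## 4 Finiteness of Betti tables

**Proof of Theorem B.** The hypotheses give upper bounds for $D$ and $\alpha$. By Proposition 3.2, the splitting type $(a_j)$ on a general line $\ell$ satisfies $|a_j|\le C'$. Consequently $0\le\delta(\ell)\le C'$.

Put $m=\delta(\ell)+\max a_j$. By Proposition 3.1, $\mathcal F^*(m)$ is generically generated by global sections. Choosing $r$ generically independent sections and dualizing, we obtain an injection $\mathcal F\to\mathcal O(m)^r$.

Let $b=n+1$ and $M=\Gamma_*(\mathcal F)$, and consider the exact sequence
$$0\to M\to P(m)^r\to Q\to0 .$$
The module $M$ is reflexive, so it has depth at least two at every prime of height at least two. By the depth lemma, all associated primes of $Q$ have height one.

Substituting $t=e^{-H}$ in $K_M(t)$ gives the Chern character of $\mathcal F$. Thus $\kappa_1(M)=c_1$ and $\kappa_2(M)=\mathrm{ch}_2+\frac12c_1$. It follows that
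$$\kappa_0(Q)=0,\qquad\kappa_1(Q)=rm-c_1,\qquad\kappa_2(Q)=r\binom{m+1}{2}+c_2-\binom{c_1+1}{2}.$$
All three are at most $C'$. By Theorem 2.3 with $c=1$, and Lemma 1.3, $Q$ is $C'$-resolved. Finally, $M$ is the direct sum of the first syzygy of $Q$ and a free summand of $P(m)^r$. So $M$ is $C'$-resolved. □

A finite projection transfers the result to arbitrary polarized schemes.

**Corollary 4.1** *Let $W$ be a projective scheme of dimension $w\ge2$, and let $\mathcal L$ be an ample, globally generated line bundle on it. Let $\mathcal F$ be a pure $w$-dimensional sheaf satisfying Serre's condition $(S_2)$. Assume that:*

- *the coefficients $e_0,e_1,e_2$ of $\chi(\mathcal F\otimes\mathcal L^j)$ have absolute value at most $C$;*
- *$H^0(\mathcal F\otimes\mathcal L^{-C}|_\Gamma)=0$ for a curve $\Gamma$ cut out by general sections of $\mathcal L$.*

*Then $H^i(\mathcal F\otimes\mathcal L^j)=0$ for $i>0$ and $j\ge C'$. It also vanishes for all $j$ when $0<i<w-C'$.*

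**Proof.** General sections of $\mathcal L$ define a finite map $\varphi:W\to\mathbb P^w$, and $\varphi_*\mathcal F$ is reflexive. Its rank, $c_1$ and $c_2$ are determined by $e_0,e_1,e_2$. Its general splitting type has entries less than $C$. Restricting subsheaves to a general line then shows $\mu_{\max}<C$. Apply Theorem B. □

## 5 Hilbert polynomials in large dimension

In this section $R_0=k$ is algebraically closed.

**Lemma 5.1** *Let $M$ be $C$-resolved. There is a homogeneous prime $\mathfrak q$ of height at most $C^2$ such that the minimal resolution of $M$ remains minimal after localizing at $\mathfrak q$.*

**Proof.** The matrices of the resolution have at most $C^2$ entries in total, and these generate a proper homogeneous ideal. Take a minimal prime of this ideal and apply Krull's height theorem. □

If $b>C^2$, the prime $\mathfrak q$ is a point of projective space. Theorems A and B therefore give the following.

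**Corollary 5.2** *For every $C$ there is $N$ such that the following hold on $\mathbb P^n$ for $n\ge N$.*

*(i) A sheaf as in Theorem B that is locally free at all points of codimension at most $N$ is a direct sum of line bundles.*

*(ii) Let $V$ be an equidimensional subscheme without embedded components whose codimension, $e_0$ and $|e_1|$ are at most $C$. Suppose that $V$ is Cohen–Macaulay at all its points of codimension at most $N$ in $\mathbb P^n$. Then its homogeneous coordinate ring is Cohen–Macaulay. The same is true with "Gorenstein" or "complete intersection" in place of "Cohen–Macaulay".*

For smooth varieties, the complete intersection statement is known; see [ESS21]. Here $V$ may be nonreduced.

Blancafort [Bla95] characterized the Hilbert polynomials of all standard algebras. We can now characterize those of Cohen–Macaulay subschemes of large dimension.

**Theorem 5.3** *Fix $h$, $e_0$ and $e_1$. There is $N$ such that the following holds for all $n\ge N$ and all integers $e_2,\dots,e_{d-1}$, where $d=n+1-h$. The polynomial*
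$$p(X)=\sum_{i=0}^{d-1}(-1)^ie_i\binom{X+d-1-i}{d-1-i}$$
*is the Hilbert polynomial of an equidimensional Cohen–Macaulay subscheme of $\mathbb P^n$ of codimension $h$ if and only if $\sum_{i<d}e_i(t-1)^i$ is the Hilbert series of a nonzero Artinian graded quotient of $k[X_1,\dots,X_h]$. In that case these subschemes form a connected subset of the Hilbert scheme.*

**Proof.** The cone over such an Artinian quotient has Hilbert polynomial $p$. Conversely, take $N\ge h+e_0$ and large enough for Corollary 5.2. The coordinate ring $P/I$ of such a subscheme is then Cohen–Macaulay. The Hilbert series of its Artinian reduction is a polynomial of degree less than $e_0\le d$. It therefore equals $\sum_{i<d}e_i(t-1)^i$.

For connectedness, change coordinates so that $X_{h+1},\dots,X_b$ is a regular sequence on $P/I$. Let $\bar I$ be the image of $I$ in $k[X_1,\dots,X_h]$. Scaling the last variables to zero gives a flat limit of $I$. This limit contains $\bar IP$ and has the same Hilbert function, so it equals $\bar IP$. The ideals $\bar I$ with a given Hilbert function form a connected family [PS05], and their cones are Cohen–Macaulay. □

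This answers the large-dimensional analogue of Hartshorne's connectedness question for Cohen–Macaulay space curves [Har04]. Our method says nothing about the original question.

**Example 5.4** The coefficient $e_1$ cannot be omitted from Theorem A. The ideals $(x^2,xy,y^2,xz^m-yw^m)$ are unmixed, of height two and multiplicity two, and their regularity is unbounded. The examples of [HMMS16] show the same for the depth defect. Reflexivity cannot be omitted from Theorem B: the ideal sheaves of all linear subspaces of codimension at least three have $c_1=c_2=0$.

**Example 5.5** The bounds in Theorem C have the right order of growth. The tangent bundle of $\mathbb P^n$ is stable and has $\Delta=n+1$.

Now let $Z$ consist of $c\ge2$ collinear points of $\mathbb P^2$, and take a locally free extension
$$0\to\mathcal O\to\mathcal F\to\mathcal I_Z\to0 .$$
This bundle is semistable, with $\mu=0$ and $\Delta=4c$. We have $H^1(\mathcal F(c-2))\ne0$, so $\operatorname{reg}\mathcal F\ge\Delta/4$. Also $\mathcal F(m)$ is not globally generated for $m<\Delta/4$.

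**Remark 5.6** Take at most $C$ forms of degree at most $C$. Their syzygy sheaf is reflexive and has $\mu_{\max}\le0$. Its rank and $c_1$ are bounded, and so is $c_2$, by Bézout's theorem. Its module of twisted sections is the syzygy module of the forms. Hence Theorem B implies Stillman's conjecture.
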